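\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\JJ}{\mathcal J}
\newcommand{\PP}{\mathcal P}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\del}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Foliations of spheres by K\"ahler manifolds]
{Foliations of $S^5$ and $S^7$\\ by K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

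\begin{abstract}
We construct smooth foliations of codimension one on $S^5$ and $S^7$ whose leaves carry smoothly varying K\"ahler structures. Firstly, we spread a family of compactified Jacobians over the Reeb foliation of $S^3$. Secondly, we deform the leaves so that they can be reglued by a non-holomorphic translation. This produces $2$-connected examples in every odd dimension at least five. In particular $S^5$ has a Levi-flat CR structure, which answers a question left open by Meersseman and Verjovsky. Finally, by letting singular fibers collide, we obtain all $28$ homotopy $7$-spheres. Hence $S^7$ has a regular Poisson structure of corank one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every odd-dimensional sphere has a smooth foliation of codimension one, by the work of Reeb, Lawson \cite{lawson}, Durfee \cite{durfee} and Tamura \cite{tamura}. So does every closed connected manifold of Euler characteristic zero \cite{thurston:fol}. Much less is known when the leaves are required to be complex or symplectic. We begin with the definitions.

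\begin{defn}
Let $\FF$ be a $C^\infty$ foliation of codimension one on a manifold $X$.
\begin{enumerate}
\item A \emph{Levi-flat structure} is a smooth endomorphism $I$ of $T\FF$ which is an integrable complex structure on each leaf.
\item A \emph{leafwise symplectic structure} is a smooth nondegenerate section $\omega$ of $\Lambda^2T^*\FF$ with $d_\FF\omega=0$.
\item If both are given and $\omega(\cdot,I\cdot)$ is symmetric and positive definite, we call $(\FF,I,\omega)$ a \emph{K\"ahler foliation}.
\end{enumerate}
\end{defn}

A foliation with a leafwise symplectic structure is the same thing as a regular Poisson structure of corank one. The Reeb foliation of $S^3$ is K\"ahler because its leaves are oriented surfaces. Our question is whether spheres of higher dimension carry such structures.

A Levi-flat structure on $S^5$ was proposed by Meersseman and Verjovsky in \cite{mv1}. They later found that the manifold constructed there is not $S^5$, and that Lawson's foliation has no Levi-flat structure at all \cite{mv2}, \cite{mv3}. This left open whether $S^5$ can be foliated by complex surfaces. Mitsumatsu \cite{mitsumatsu} proved that Lawson's foliation of $S^5$ does have a leafwise symplectic structure (see also \cite{mori}), so the first open case of the symplectic problem is $S^7$. Leafwise \emph{conformal} symplectic structures are more flexible \cite{bm}. We know of no earlier Levi-flat structure on a sphere of dimension greater than $3$, and of no leafwise symplectic structure on a sphere of dimension greater than $5$.

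We settle both problems by proving the following.
\begin{itemize}
\item \emph{The sphere $S^5$ carries a K\"ahler foliation} (Theorem \ref{thm:S5}).
\item \emph{Every homotopy $7$-sphere, including the standard one, carries a K\"ahler foliation} (Theorem \ref{thm:S7}).
\end{itemize}
We also obtain $2$-connected examples in all odd dimensions at least five (Theorem \ref{thm:2conn}). Spheres of dimension at least nine are not reached (Remark \ref{rem:adams}).

Our approach has some parallels with the deformation theory of L\^e and Oh \cite{leoh}. There, local two-forms are required to agree only up to constant factors. Deformations are given by sections $s$ solving a master equation $(\omega-d^bs)^{k+1}=0$, the ambient form may undergo a bulk deformation, and the obstructions lie in \emph{leafwise} cohomology. Here, gluing by a homothety lets a pencil of Jacobians spiral onto a compact leaf (section \ref{sec:reeb}). A smooth section of the pencil then gives a bulk deformation of the leaves, whose master equation holds automatically (section \ref{sec:master}). The deformation makes the fibers homologous to zero in the ambient manifold, as they must be in a sphere, while they remain essential in each leaf.

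Two ideas come from the literature. Kasuya, Kodama, Mitsumatsu and Mori \cite{kkmm} described the foliations of $S^5$ associated with simple elliptic and cusp singularities as pull-backs of the Reeb foliation under singular torus fibrations. This is the closest earlier work. Their fibrations have monodromy of infinite order at infinity. Ours have monodromy of finite order, and the complex structures of the fibers converge at the compact leaf. Regluing a torus fibration by translations goes back to Kodaira \cite{kodaira}, and its description by two-forms appears in \cite{verbitsky}.

\section{Pencils of compactified Jacobians}\label{sec:pencil}

In this section, we describe the model for the noncompact leaves and compute its homology. Homology has integer coefficients throughout.

Fix $g\geq1$ and put $m=2g+1$. Let $\PP$ be the space of monic complex polynomials of degree $m$ whose roots have multiplicity at most two. For $p\in\PP$ let $C_p$ be the curve $y^2=p(x)$, completed by one smooth point at infinity. It is irreducible and nodal, of arithmetic genus $g$. Let $\JJ\to\PP$ be the family of compactified Jacobians, whose properties (J1)--(J4) are recalled in subsection \ref{subsec:jac}. For $g=1$, which suffices for $S^5$, this is just the family of cubics $C_p$.

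The group $\C^*$ acts on $\PP$ by
$$
(\lambda\star p)(x)=\lambda^{2m}p(\lambda^{-2}x).
$$
The action lifts to the curves by $(x,y)\mapsto(\lambda^2x,\lambda^my)$, and hence to $\JJ$. For every monic $q$ of degree $m$, the same formula gives
\begin{equation}\label{eq:scale}
\lambda\star(q+tx)=\lambda\star q+\lambda^{4g}tx,
\qquad \lim_{\lambda\to0}\lambda\star q=x^m.
\end{equation}

If $p$ has simple roots, the fiber of $\JJ$ is the torus $H_1(C_p;\R)/H_1(C_p;\Z)$. Over this locus $\JJ$ therefore has a canonical flat connection. Flat local sections are real linear combinations of periods, so they are holomorphic. We call translations by such sections \emph{flat translations}.

Let $\CA$ be the set of monic polynomials $q$ of degree $m$ such that $q(0)\neq0$ and
$$
R_q(x)=-q(x)/x
$$
has $m$ distinct critical points in $\C^*$. These are then nondegenerate. Let $\CA^\circ\subset\CA$ be the subset where the $m$ critical values are distinct. The roots of $q+tx$ are the solutions of $R_q(x)=t$. Thus for $q\in\CA$ we may pull back $\JJ$ by $t\mapsto q+tx$, obtaining
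$$
\Pi:\widehat W_q\to\C.
$$
The node at a double root $x_0$ has as smoothing parameter the critical value of $q+tx$ near $x_0$. Its $t$-derivative is $x_0\neq0$. By (J2), $\widehat W_q$ is a complex manifold of dimension $g+1$ when $q\in\CA^\circ$.

All the polynomials $q$ used below will lie in some ball $\CB$ of monic polynomials. By \eqref{eq:scale}, we can fix $\rho$ such that $q+tx$ has simple roots whenever $q\in\CB$ and $|t|\geq\rho$. Put
$$
D=\{|t|\leq\rho\},\qquad W_q=\Pi^{-1}(D),\qquad q_0=x^m+1,\qquad W=W_{q_0}.
$$
Flat transport over $\CB$, with $t$ fixed, identifies collars of all the boundaries $\del W_q$. So a loop in $\CA^\circ\cap\CB$ based at $q_0$ has a monodromy $\phi:W\to W$ which is the identity near $\del W$.

Let $T=\Pi^{-1}(0)\subset W$ and $V=H_1(T)=H_1(C_{q_0})$, so that $H_k(T)=\Lambda^kV$. The critical values $t_1,\dots,t_m$ of $R_{q_0}$ are the vertices of a regular polygon centered at $0$. We number them cyclically, with indices modulo $m$. Let $v_i\in V$ be the vanishing cycle of the segment $[0,t_i]$.

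\begin{lem}\label{lem:cycles}
We have $v_i\cdot v_{i+1}=\pm1$, and $v_i\cdot v_j=0$ for $j\neq i\pm1$. Any $2g$ of the $v_i$ form a basis of $V$. With suitable orientations,
\begin{equation}\label{eq:sum}
v_1+\dots+v_m=0.
\end{equation}
\end{lem}

\begin{proof}
The critical points of $R_{q_0}=-(x^{2g}+x^{-1})$ are the solutions of $2gx^m=1$. The function $R_{q_0}$ is real on the arc
$$
\Big\{re^{\sqrt{-1}\alpha}\ \Big|\ r^m=\frac{\sin\alpha}{\sin2g\alpha},\ |\alpha|\leq\frac{\pi}{m}\Big\}.
$$
This arc joins two adjacent roots of $q_0$ and contains exactly one critical point, at $\alpha=0$. Each half of it is therefore mapped homeomorphically onto the same segment $[0,t_i]$. Its preimage in $C_{q_0}$ is the vanishing cycle $v_i$.

Rotating by the $m$-th roots of unity, we see that the $v_i$ lie over the successive sides of an embedded polygon whose vertices are the finite branch points. This gives the intersection numbers. Any $2g$ of the cycles form a chain with unimodular intersection matrix, hence a basis. Since $m$ is odd, we can orient the cycles so that all $v_i\cdot v_{i+1}$ are equal. Then $\sum v_i$ is orthogonal to $V$, and so vanishes.
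\end{proof}

In particular $v_i^\perp$ has the basis $\{v_j\mid j\neq i\pm1\}$. Put
$$
K_i^k=v_i\wedge\Lambda^{k-1}v_i^\perp\subset\Lambda^kV.
$$
By (J3), $W$ is homotopy equivalent to $T$ with $m$ copies of $D^2\times T^{2g-2}$ attached. The $i$-th copy is attached along the subtorus spanned by $v_i^\perp$, with $\del D^2$ in the class $v_i$. Hence
\begin{equation}\label{eq:relative}
H_{k+1}(W,T)=\bigoplus_iK_i^k,
\end{equation}
and the boundary map $\del_k:\bigoplus_iK_i^k\to\Lambda^kV$ is the sum. We call the images $\xi_i\in K_i^k$ of a class $\xi\in H_{k+1}(W)$ its \emph{components}.

\begin{prop}\label{prop:homology}
\begin{enumerate}
\item $W$ is simply connected.
\item $H_2(W)$ is free of rank two. A basis consists of the image $\mu$ of $v_1\wedge v_2\in H_2(T)$ and any class $\delta$ with components $(v_1,\dots,v_m)$.
\item Let $g=2$. Then $H_4(W)\cong\Z^2$, and $H_3(T)\to H_3(W)$ is zero. The components embed $H_3(W)$ as a direct summand of $(\Lambda^2V)^5$, with basis $z_1,\dots,z_5$. Here $z_i$ has component $v_i\wedge v_{i+2}$ at $i$, component $-v_i\wedge v_{i+2}$ at $i+2$, and no others.
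\end{enumerate}
\end{prop}

\begin{proof}
We have $\pi_1(W)=V/\langle v_1,\dots,v_m\rangle=0$. The kernel of $\del_1$ is generated by $(v_1,\dots,v_m)$.

The image of $\del_2$ is spanned by the $v_i\wedge v_j$ with $j\neq i\pm1$. Wedging \eqref{eq:sum} with $v_i$ shows that $v_i\wedge v_{i+1}$ and $v_{i-1}\wedge v_i$ agree modulo this image. So the cokernel is generated by $v_1\wedge v_2$. It is infinite cyclic, since the intersection form vanishes on the image and is $\pm1$ on $v_1\wedge v_2$. The exact sequence of $(W,T)$ now gives (2).

Let $g=2$. Under $\Lambda^3V\cong V^*\cong V$, the group $K_i^3$ corresponds to $\Z v_i$. Thus $\del_3$ is onto, with kernel $\Z$. As $K_i^4=0$, this proves the first two claims of (3) and shows that $H_3(W)=\ker\del_2$.

The group $K_i^2$ is a direct summand of $\Lambda^2V$ with basis $v_i\wedge v_{i+2}$, $v_i\wedge v_{i-2}$. The five elements $v_i\wedge v_{i+2}$ span the image of $\del_2$, which has rank five, so they are independent. Up to sign, each occurs in exactly two of these bases. The description of $\ker\del_2$ follows.
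\end{proof}

\section{K\"ahler foliations over the Reeb foliation}\label{sec:reeb}

In this section, we associate a closed manifold with a K\"ahler foliation to every smooth loop $q_\theta\in\CA^\circ$, $\theta\in\R/\Z$, based at $q_0$.

\subsection{Coordinates on the Reeb foliation}

Let $U_+$ and $U_-$ be two copies of the open solid torus
$$
(\C\times\R)\big/\big\langle(t,\theta)\mapsto(e^{2\pi}t,\theta+1)\big\rangle,
$$
foliated by the complex lines $\theta=\mathrm{const}$. Let $U_0=(\C/\Z[\sqrt{-1}])\times\R$, with coordinates $(u,r)$. Choose a decreasing diffeomorphism $\psi:(0,\infty)\to\R$ with $\psi(r)=e^{1/r}$ for small $r$. We identify $\{\pm r>0\}\subset U_0$ with $\{t\neq0\}\subset U_\pm$ by
\begin{equation}\label{eq:glue}
(t,\theta)=
\begin{cases}
\big(e^{2\pi u},\ \re u-\psi(r)\big), & r>0,\\
\big(e^{-2\pi\sqrt{-1}u},\ \im u-\psi(-r)\big), & r<0.
\end{cases}
\end{equation}
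The meridians of $U_+$ and $U_-$ are the periods $\sqrt{-1}$ and $1$, so the union is $S^3$.

For small $r>0$ the foliation is the kernel of $dr+r^2e^{-1/r}\,d\re u$, and there is a similar formula for $r<0$. It thus extends smoothly across the compact leaf $r=0$. The function $u$ is a holomorphic coordinate on the leaves in $U_0$. This is the Reeb foliation with a Levi-flat structure (cf.\ \cite{mv1}).

\subsection{The fibration}

Put $c=\pi/(2g)$. On the covering $\C\times\R$ of $U_+$ define
\begin{equation}\label{eq:P+}
P_+(t,\theta)=e^{c\theta}\star q_\theta+tx
=e^{c\theta}\star\big(q_\theta+e^{-2\pi\theta}tx\big).
\end{equation}
On the covering $\C\times\R$ of $U_0$ define
\begin{equation}\label{eq:P0}
P_0(u,r)=
\begin{cases}
e^{-c(\psi(r)+\sqrt{-1}\im u)}\star q_{\re u-\psi(r)}+x, & r>0,\\
x^m+x, & r\leq0.
\end{cases}
\end{equation}
On the covering of $U_-$ put $P_-=x^m+x$.

\begin{prop}\label{prop:leviflat}
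The pull-backs of $\JJ$ by $P_+$, $P_0$, $P_-$ glue to a closed manifold $X'$ of dimension $2g+3$, with a map $\Pi:X'\to S^3$. The pull-back $\FF$ of the Reeb foliation is a smooth foliation. It has a Levi-flat structure $I$ for which $\Pi$ is leafwise holomorphic.
\end{prop}

\begin{proof}
By \eqref{eq:scale} and \eqref{eq:glue}, we have $P_0=e^{-cu}\star P_+$ for $r>0$. So all three maps are leafwise holomorphic.

As $r\to0^+$, every derivative of $P_0-(x^m+x)$ is bounded by $Ce^{-2c\psi(r)}\psi(r)^N$ for suitable constants $C,N$. Indeed $q_\theta$ is periodic, and each derivative of $\psi$ is bounded by a power of $\psi$. Hence $P_0$ is smooth across $r=0$.

The three maps satisfy
\begin{gather*}
P_+(e^{2\pi}t,\theta+1)=e^{c}\star P_+(t,\theta),\qquad
P_-=e^{-\sqrt{-1}c}\star P_-,\\
P_0(u+1,r)=P_0(u,r),\qquad
P_0(u+\sqrt{-1},r)=e^{-\sqrt{-1}c}\star P_0(u,r).
\end{gather*}
We lift the deck transformations to the pull-backs of $\JJ$ using these constants, with the generator for $U_-$ acting by $e^{-\sqrt{-1}c}$. We glue by the action of $e^{-cu}$ over $r>0$ and by the identity over $r<0$. Both gluings are leafwise holomorphic and intertwine the lifted deck transformations.

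Singular fibers occur only over $U_+$. There, by \eqref{eq:P+}, we have the smooth family of complex manifolds $\widehat W_{q_\theta}$. Elsewhere $X'$ is locally the pull-back of a holomorphic submersion by a smooth leafwise holomorphic map. This proves the proposition.
\end{proof}

\begin{prop}\label{prop:kahler}
Let $Z\subset S^3$ be a compact set of regular values of $\Pi$. There is a leafwise K\"ahler form $\omega$ on $(X',\FF,I)$ which is invariant under flat translations over a neighborhood of $Z$.
\end{prop}

\begin{proof}
The equivariant line bundle of (J1) induces a leafwise holomorphic line bundle on $X'$. Over small open subsets of $S^3$, relative ampleness gives Hermitian metrics on it whose leafwise curvature is positive on $\ker d\Pi$. Over regular values we take the metrics of (J4), whose curvature is also invariant under flat translations. Two metrics of this second kind have the same curvature on each fiber, so their ratio is a function on the base.

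Patch the logarithms of these metrics by a partition of unity on $S^3$, using only metrics of the second kind near $Z$. Let $\kappa$ be the leafwise curvature form. It is $d_\FF$-closed and of type $(1,1)$. The terms containing derivatives of the partition of unity vanish on pairs of vectors in $\ker d\Pi$, so $\kappa$ is positive on $\ker d\Pi$. Near $Z$ the patched metric is locally a metric of the second kind times a function on the base. Hence $\kappa$ is invariant there.

Let $\sigma$ be a positive leafwise area form on $S^3$. The $(1,1)$-form $\Pi^*\sigma$ is semipositive with kernel $\ker d\Pi$. By compactness, as in \cite{thurston:sympl}, the form $\omega=\kappa+N\Pi^*\sigma$ is positive for large $N$.
\end{proof}

\section{Master equation and bulk deformations of the leaves}\label{sec:master}

The fibration $X'\to S^3$ has a zero section, so $X'$ cannot be a sphere. In this section, we modify it along the leaves.

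Call a smooth section $s$ of $\Pi:W\to D$ \emph{admissible} if it equals the zero section near $\del D$ and near $t_1,\dots,t_m$. Translation by $s$ is a diffeomorphism $\tau_s$ of $W$. It is the identity near the boundary and near the singular fibers.

\begin{lem}\label{lem:bulk}
Let $s$ be admissible. Let $\omega$ be a K\"ahler form on $(W,I)$ which is invariant under flat translations over a neighborhood of $\supp s$. Then there is a smooth path of K\"ahler structures $(I^\chi,\omega^\chi)$, $0\leq\chi\leq1$, from $(I,\omega)$ to $\tau_s^*(I,\omega)$. It is constant outside $\Pi^{-1}(\supp s)$ and depends smoothly on $\omega$.
\end{lem}

\begin{proof}
Over a small disc in the given neighborhood, trivialize the fibration by the flat connection and lift $s$ to a map $h$ with values in $V\otimes\R$. Define
$$
(I^\chi,\omega^\chi)=\tau_{\chi h}^*(I,\omega).
$$
This is a K\"ahler structure, being the pull-back of one by a diffeomorphism. Another lift is $h+v$ with $v\in V$. The flat translation $\tau_{\chi v}$ preserves both $I$ and $\omega$, so the local definitions agree. Off $\supp s$ we may take $h=0$.
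\end{proof}

\begin{rem}
For $g=1$ the lemma has a direct description in the terms of \cite{leoh}. The bundle $T^{0,1}W$ is the null distribution of $\Omega=dt\wedge dx/y$. The deck transformation over $U_+$ multiplies $\Omega$ by the constant $e^{3\pi/2}$, as in the cocycle condition for locally conformal symplectic forms. In the fiber coordinate $\int dx/y$, the lift $h$ is a complex function, and
$$
\tau_{\chi h}^*\Omega=\Omega-d\varsigma,\qquad \varsigma=\chi h\,dt.
$$
The condition that this form keep the rank of $\Omega$ is the master equation
$$
(\Omega-d\varsigma)^2=0.
$$
Its linear and quadratic terms vanish separately, because $\varsigma$ comes from a complex curve.
\end{rem}

We refer to subsection \ref{subsec:ob} for open books and variation maps.

\begin{thm}\label{thm:openbook}
Let $\phi$ be the monodromy of a loop in $\CA^\circ$ based at $q_0$, and let $s$ be admissible. Then the open book $X(W,\phi\circ\tau_s)$ carries a K\"ahler foliation.
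\end{thm}

\begin{proof}
Parametrize the loop so that $q_\theta=q_0$ for $0\leq\theta\leq\frac12$, and form $X'$. Put $\tilde t=e^{-2\pi\theta}t$ on $U_+$. By \eqref{eq:P+}, the part of $X'$ over $\{|\tilde t|\leq\rho\}$ is the bundle over $\R/\Z$ with fibers $W_{q_\theta}$.

The closure of the rest of $S^3$ is a solid torus of regular values. Its meridians are the circles $\tilde t=\mathrm{const}$. Flat transport over the meridian discs identifies its preimage with $\del W\times D^2$. On the boundary, this is the trivialization used to define $\phi$. Hence $X'=X(W,\phi)$.

The part over $\{|\tilde t|\leq\rho,\ 0\leq\theta\leq\frac12\}$ is a box $W\times[0,\frac12]$ foliated by copies of $W$. Apply Proposition \ref{prop:kahler} with $Z=\supp s\times[0,\frac12]$, and let $\omega_\theta$ be the resulting form on $W\times\{\theta\}$. Choose a smooth function $\chi:[0,\frac12]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $\frac12$. Give $W\times\{\theta\}$ the K\"ahler structure
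$$
\big(I^{\chi(\theta)},\ \omega_\theta^{\chi(\theta)}\big)
$$
of Lemma \ref{lem:bulk}.

This agrees with the old structure near the bottom and the side of the box. Near the top it is the pull-back of the old structure by $\tau_s$. Remove the box and glue it back by $\tau_s$ on the top and by the identity elsewhere. The K\"ahler foliations match, and the resulting manifold is $X(W,\phi\circ\tau_s)$.
\end{proof}

\section{Variation of a translation; the five-sphere}\label{sec:five}

In this section, we choose the section $s$ and compute the variation of $\tau_s$.

Choose disjoint properly embedded arcs $\gamma_1,\dots,\gamma_m$ in $D$ such that $\gamma_i$ cuts off a half-disc containing $t_i$ and no other critical value. We arrange that $\gamma_i$ meets $\bigcup_j[0,t_j]$ once, transversally, in the interior of $[0,t_i]$. Orient the arcs as part of the boundary of the central region, over which the flat connection trivializes $W$.

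By \eqref{eq:relative}, the intersection of a class $\xi\in H_{k+1}(W)$ with $\Pi^{-1}(\gamma_i)=\gamma_i\times T$ is $\pm\xi_i\in H_k(T)$.

\begin{lem}\label{lem:section}
There is an admissible section $s$ whose restriction to each $\gamma_i$ is a loop in $T$ of class $v_i$.
\end{lem}

\begin{proof}
Put $s=0$ on $\del D$ and prescribe such loops on the arcs. By \eqref{eq:sum}, the section extends over the central region.

Over a circle around $t_i$, homotopy classes of sections form the group $V/(A_i-1)V$, where $A_i$ is the monodromy. The Picard--Lefschetz formula gives $(A_i-1)V=\Z v_i$. So our section over the boundary of the $i$-th half-disc is homotopic to zero. It therefore extends over the half-disc as a section vanishing near $t_i$. Smoothing it gives an admissible section.
\end{proof}

From now on $s$ denotes this section.

\begin{prop}\label{prop:var}
The map $\var_2(\tau_s):H_2(W,\del W)\to H_2(W)$ is surjective. If $g=2$, it is bijective and $\var_3(\tau_s)=0$.
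\end{prop}

\begin{proof}
For $\alpha\in H_k(T)$, consider the relative class $\gamma_i\times\alpha$. Translation by $s$ sweeps $\alpha$ around a loop of class $v_i$. Hence
\begin{equation}\label{eq:sweep}
\var(\tau_s)(\gamma_i\times\alpha)=\pm\,\iota_*(v_i\wedge\alpha),
\end{equation}
where $\iota:T\to W$ is the inclusion. In particular $\mu$ lies in the image.

The variation of the zero section is the cycle $s(D)-0(D)$. It meets $\Pi^{-1}(\gamma_i)$ in a loop of class $\pm v_i$. So its image in $\ker\del_1$ is a generator, and it equals $\pm\delta$ modulo $\mu$. Surjectivity follows from Proposition \ref{prop:homology}(2).

Let $g=2$. By Lefschetz duality and Proposition \ref{prop:homology}(3), we have $H_2(W,\del W)\cong H^4(W)\cong\Z^2$. Hence $\var_2(\tau_s)$ is bijective.

Since $H_2(W)$ is free, intersection identifies $H_3(W,\del W)$ with the dual of $H_3(W)$. The latter group is a direct summand of $(\Lambda^2V)^5$. Every functional on it therefore has the form $\xi\mapsto\sum_i\xi_i\wedge\alpha_i$ with $\alpha_i\in\Lambda^2V$. Thus the classes $\gamma_i\times\alpha$ generate $H_3(W,\del W)$. By \eqref{eq:sweep}, their variations lie in $\iota_*H_3(T)=0$.
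\end{proof}

\begin{thm}\label{thm:2conn}
For every $g\geq1$, the closed $(2g+3)$-manifold $X(W,\tau_s)$ is $2$-connected and carries a K\"ahler foliation.
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:openbook} to the constant loop. The page is simply connected and its boundary is connected, so $H_1(W,\del W)=0$. By (O1), the open book is simply connected and its second homology is the cokernel of $\var_2(\tau_s)$. This vanishes by Proposition \ref{prop:var}.
\end{proof}

A closed $2$-connected $5$-manifold is diffeomorphic to $S^5$ \cite{smale}. Taking $g=1$, we obtain the first of our main results.

\begin{thm}\label{thm:S5}
The sphere $S^5$ carries a K\"ahler foliation. In particular, it has a smooth foliation by complex surfaces.
\end{thm}

\begin{rem}
The only compact leaf is a bielliptic surface. It is fibered over $\C/\Z[\sqrt{-1}]$ with fiber $E=\{y^2=x^3+x\}$ and monodromy of order four. On one side of it the leaves are $\C\times E$. On the other side they are twists of the elliptic surface $y^2=x^3+tx+1$.
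\end{rem}

\section{Collisions of singular fibers; the seven-sphere}\label{sec:seven}

In this section $g=2$. We choose the loop $q_\theta$ so as to kill the third homology, and then adjust the smooth structure.

\begin{lem}\label{lem:move}
For each $i$ there is a path $q^\e\in\CA$, $0\leq\e\leq1$, with $q^1=q_0$, such that the critical values of $R_{q^\e}$ are $\e t_i$, $\e t_{i+2}$ and the remaining three $t_j$. Near $\e=0$ it extends to a holomorphic family with critical values given by the same formulas.
\end{lem}

\begin{proof}
Let $D'$ be a thin disc around $[0,t_i]\cup[0,t_{i+2}]$. By the proof of Lemma \ref{lem:cycles}, the monodromies of $R_{q_0}$ around $t_i$ and $t_{i+2}$ are disjoint transpositions. So the two corresponding critical points lie in different components $D_i$, $D_{i+2}$ of $R_{q_0}^{-1}(D')$.

For $j=i,i+2$, choose a compactly supported isotopy $h_j^\e$ of $D'$ such that $h_j^1=\mathrm{id}$, $h_j^\e(t_j)=\e t_j$, and $h_j^\e$ is a translation near $t_j$. Replace $R_{q_0}$ by $h_j^\e\circ R_{q_0}$ on $D_j$. This gives a family of branched coverings of the Riemann sphere. Each has five simple critical points over $\C$, one simple pole, and one pole of order four.

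Pull back the complex structure. By uniformization with parameters, there is a coordinate $x$, depending continuously on $\e$, in which these poles are $0$ and $\infty$ and the leading term is $-x^4$. We take the original coordinate at $\e=1$. The covering is then $R_{q^\e}$ with $q^\e\in\CA$.

At a critical point $x_j$, the derivative of the critical value with respect to the coefficient of $x^k$ in $q$ is $-x_j^{k-1}$. By the Vandermonde determinant, the critical values are local holomorphic coordinates on $\CA$. This gives smoothness of the path and the last assertion.
\end{proof}

Let $\ell_i$ be the loop in $\CA^\circ$ which follows this path to a small $\e>0$, circles $\e=0$ once, and returns. Denote its monodromy by $\phi_i$. We take the ball $\CB$ large enough to contain these paths and discs.

\begin{prop}\label{prop:twist}
The diffeomorphism $\phi_i$ is isotopic, relative to the boundary, to the Dehn twist about a vanishing $3$-sphere of class $\pm z_i$.
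\end{prop}

\begin{proof}
Consider the family $W_{q^\e}$ over a small disc of parameters $\e$. The only curve in it with two nodes occurs at $(\e,t)=(0,0)$. Its normalization is rational, so exactly one point of its compactified Jacobian fails to be locally free at both nodes. At every other point $\e$ is a submersion, by (J2) and the transversality noted in section \ref{sec:pencil}.

The two smoothing parameters are unit multiples of $t-\e t_i$ and $t-\e t_{i+2}$. By (J2), after absorbing the units, the total space has coordinates $x_1,y_1,x_2,y_2$ at the exceptional point with
$$
t-\e t_i=x_1y_1,\qquad t-\e t_{i+2}=x_2y_2.
$$
Thus
$$
(t_{i+2}-t_i)\,\e=x_1y_1-x_2y_2,
$$
and the critical point is nondegenerate. The boundary trivialization extends over the disc, so (O2) applies.

The vanishing sphere is the set $\{|x_1|=|y_1|,\ |x_2|=|y_2|\}$ over the segment from $\e t_i$ to $\e t_{i+2}$. Deform this segment to the broken line through $0$. The fiber of the sphere over $0$ is the product of the two vanishing circles, of class $\pm v_i\wedge v_{i+2}$. It cuts the sphere into two solid tori, lying over $[0,\e t_i]$ and $[0,\e t_{i+2}]$. The radial segments remain a system of vanishing paths as $\e$ increases to $1$. So the components of the sphere are those of $\pm z_i$.
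\end{proof}

\begin{prop}\label{prop:homotopysphere}
Let $\phi=\phi_5\circ\dots\circ\phi_1$. Then $X=X(W,\phi\circ\tau_s)$ is a homotopy $7$-sphere.
\end{prop}

\begin{proof}
By (O2), $\var_2(\phi)=0$, and so $\phi$ acts trivially on $H_2(W)$. Formula \eqref{eq:composition} and Proposition \ref{prop:var} give
$$
\var_2(\phi\circ\tau_s)=\var_2(\tau_s),\qquad
\var_3(\phi\circ\tau_s)=\var_3(\phi).
$$
The first map is bijective. For $\xi\in H_3(W,\del W)$, applying (O2) five times gives
$$
\var_3(\phi)(\xi)=\sum_in_iz_i,\qquad
n_i=\pm\Big(\xi\cdot z_i+\sum_{j<i}n_j\,z_j\cdot z_i\Big).
$$
The $z_i$ form a basis of $H_3(W)$, so by duality the five integers $\xi\cdot z_i$ can be prescribed arbitrarily. The system is triangular with diagonal entries $\pm1$. Hence $\var_3(\phi)$ is surjective.

By (O1), $X$ is simply connected and $H_2(X)=H_3(X)=0$. Poincar\'e duality finishes the proof.
\end{proof}

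\begin{thm}\label{thm:S7}
Every homotopy $7$-sphere carries a K\"ahler foliation.
\end{thm}

\begin{proof}
The classes $z_1$ and $z_2$ are represented over the arcs $[t_1,0]\cup[0,t_3]$ and $[t_2,0]\cup[0,t_4]$. These cross once, at $0$. The fibers there have classes $v_1\wedge v_3$ and $v_2\wedge v_4$. Since $v_1,\dots,v_4$ form a basis of $V$, we obtain $z_1\cdot z_2=\pm1$.

The $6$-manifold $W$ is simply connected. By the Whitney trick, we can isotope the two vanishing spheres, together with their neighborhoods $D^*S^3$, until they meet transversally at one point. Up to isotopy, the plumbing at this point is determined by two signs, those of the determinants of the maps exchanging base and fiber. A reflection of one sphere commutes with its Dehn twist and changes both signs. Their product is fixed, because both neighborhoods carry the complex orientation. Thus $\phi_1$ and $\phi_2$ are isotopic to the two standard twists in a copy of the $A_2$ Milnor fiber inside $W$.

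By (O3), $(\phi_1\phi_2)^6$ is isotopic to a diffeomorphism supported in a ball, representing a generator $\Sigma$ of $\Theta_7\cong\Z/28$. Consequently
$$
X\big(W,(\phi_1\phi_2)^{6k}\circ\phi\circ\tau_s\big)\cong X\,\#\,k\Sigma,
\qquad 0\leq k<28,
$$
where $X$ is as in Proposition \ref{prop:homotopysphere}. These are all the homotopy $7$-spheres. Each carries a K\"ahler foliation by Theorem \ref{thm:openbook}.
\end{proof}

\begin{cor}
The standard sphere $S^7$ has a Levi-flat CR structure and a regular Poisson structure of corank one.
\end{cor}

\begin{rem}\label{rem:adams}
For $g\geq3$, Theorem \ref{thm:openbook} never produces a sphere. The generalized Jacobians act on the fibers. The stabilizers are trivial except at the critical points, where they are $\C^*$. The Lie algebras form a real vector bundle of rank $2g$ on $S^3$. Along the link of critical values, choose $2g-3$ sections independent modulo the stabilizers. They extend to independent sections on $S^3$, since the Stiefel manifold $V_{2g-3}(\R^{2g})$ is $2$-connected. So the total space has $2g-3$ independent vector fields, which is more than $S^{2g+3}$ has \cite{adams}.
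\end{rem}

\section{Appendix}

\subsection{Compactified Jacobians}\label{subsec:jac}

We collect here the standard facts used above. The fiber of $\JJ$ over $p$ parametrizes torsion-free sheaves of rank one and degree zero on $C_p$.

\smallskip
\noindent (J1) The family $\JJ\to\PP$ is projective, and is functorial for isomorphisms of families of curves \cite{ak}. Its total space is smooth by (J2). A power of a relatively ample line bundle is therefore $\C^*$-equivariant \cite{sumihiro}.

\smallskip
\noindent (J2) The smoothing parameters of the nodes of $C_p$ are part of a coordinate system on $\PP$. Suppose a sheaf fails to be locally free at exactly $k$ nodes. Near it, the map $\JJ\to\PP$ has the form
$$
(x_1,y_1,\dots,x_k,y_k,w,b)\longmapsto(x_1y_1,\dots,x_ky_k,b),
\qquad w\in\C^{g-k},
$$
where the first $k$ coordinates on $\PP$ are the smoothing parameters of those nodes \cite{os}, \cite{ckv}.

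\smallskip
\noindent (J3) Near a curve with one node, $\JJ$ is the standard degeneration of abelian varieties of torus rank one \cite{igusa}, \cite{alexeev}. The singular locus of the special fiber is the Jacobian of the normalization. If $v$ is the vanishing cycle of the curve, the vanishing circles $|x_1|=|y_1|$ have class $\pm v$. Up to isotopy, they sweep out the subtorus spanned by $v^\perp$, fibered by the cosets of the circle spanned by $v$.

\smallskip
\noindent (J4) Over a small ball of smooth curves, a relatively ample bundle is a translate of a bundle of theta functions by a holomorphic section. The curvature of the usual metric on theta functions is the form with constant coefficients in flat coordinates, called the Betti form \cite{mok}. So our bundle has a metric whose curvature is positive on the fibers and invariant under flat translations.

\subsection{Open books and Dehn twists}\label{subsec:ob}

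Let $W$ be a compact connected manifold with nonempty connected boundary, and let $\phi$ be a diffeomorphism equal to the identity near $\del W$. The open book $X(W,\phi)$ is the mapping torus of $\phi$ with $\del W\times D^2$ attached. The variation
$$
\var_k(\phi):H_k(W,\del W)\to H_k(W)
$$
sends a relative cycle $\xi$ to $\phi(\xi)-\xi$. It satisfies
\begin{equation}\label{eq:composition}
\var(\phi\circ\phi')=\var(\phi)+\phi_*\circ\var(\phi').
\end{equation}

\smallskip
\noindent (O1) For $X=X(W,\phi)$, the map $\pi_1(W)\to\pi_1(X)$ is onto. The quotient $X/W$ is the suspension of $W/\del W$, and the exact sequence of the pair reads
$$
H_k(W,\del W)\xrightarrow{\var_k}H_k(W)\to H_k(X)\to
H_{k-1}(W,\del W)\xrightarrow{\var_{k-1}}H_{k-1}(W).
$$

\smallskip
\noindent (O2) Consider a holomorphic family of compact threefolds with boundary over a disc, trivialized along the boundary, with smooth total space and a single nondegenerate critical point. Its monodromy is the Dehn twist supported in a neighborhood $D^*S^3$ of the vanishing sphere $z$. We have $\var_2=0$ and $\var_3(\xi)=\pm(\xi\cdot z)z$. See \cite{agv}.

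\smallskip
\noindent (O3) The group $\Theta_7$ of homotopy $7$-spheres is cyclic of order $28$ \cite{km}. Composing the monodromy of a $7$-dimensional open book with a diffeomorphism supported in a ball takes the connected sum with the corresponding twisted sphere.

Let $P$ be the Milnor fiber of $x_1^2+x_2^2+x_3^2+x_4^3$. It is the plumbing of two copies of $D^*S^3$, with Dehn twists $\tau_a,\tau_b$. Then $(\tau_a\tau_b)^6$ is isotopic, relative to $\del P$, to a diffeomorphism supported in a ball which represents a generator of $\Theta_7$ (cf.\ \cite{krylov}).

Indeed, it acts trivially on homology. Its mapping torus covers a link exterior in $S^7$, and so has trivial Pontryagin class. By Kreck's description of the mapping class group of $S^3\times S^3$ \cite{kreck}, these two properties imply that it can be supported in a ball. Finally, $X(P,(\tau_a\tau_b)^{-1})$ is $S^7$, whereas $X(P,(\tau_a\tau_b)^5)$ is the Brieskorn sphere $\Sigma(2,2,2,3,5)$, which generates $\Theta_7$ \cite{brieskorn}.

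\end{document}
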